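\documentclass{article}
\usepackage[margin=32mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eqdef}{\coloneqq}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\s}{\mathsf s}
\newcommand{\tm}{\mathsf t}
\newcommand{\blk}{\mathfrak b}
\newcommand{\dmu}{\,\mathrm d\mu}
\DeclareMathOperator{\e}{e}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\hgt}{ht}

\title{Thue--Morse along polynomials in every short interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

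\begin{document}
\maketitle

\begin{abstract}
Let $\tm$ be the Thue--Morse sequence. Spiegelhofer proved that $\tm(n^3)$ takes each of its two values with asymptotic density $1/2$. We prove that this equidistribution holds in \emph{every} interval $(x,x+y]$ with $y\ge x^\varepsilon$, with a power saving. It persists down to $y=x^{C\log\log\log x/\log\log x}$.

The result holds for the sum of digits in any base $q$, modulo any $m$ coprime to $q-1$, along any polynomial $P$ of degree at least two with $P(\N)\subseteq\N$. It also holds for blocks of consecutive terms, so these sequences are normal in all such intervals. We show in addition that they have level of distribution $1$. Both statements come from an exponential sum estimate in which the lower coefficients of the polynomial may be as large as any power of the length of the sum.
\end{abstract}

\tableofcontents

\section{Introduction}
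Write $\s_q(n)$ for the sum of the digits of $n\in\N$ in base $q\ge2$. The {\sc Thue--Morse} sequence
\[\tm=\mathtt{0110100110010110}\cdots\]
is given by $\tm(n)=\s_2(n)\bmod2$. The simplest case of our main theorem says that for each $\varepsilon>0$ there is a $c>0$ such that
\begin{equation}\label{eq:simple}
\#\bigl\{x<n\le x+y:\tm(n^3)=\mathtt0\bigr\}=\frac y2+O_\varepsilon\bigl(y^{1-c}\bigr)
\qquad(x\ge1,\ y\ge x^\varepsilon).
\end{equation}

The subject goes back to {\sc Gelfond}~\cite{Gelfond}. He showed that $\s_q$ is equidistributed modulo $m$ along arithmetic progressions when $\gcd(m,q-1)=1$. This hypothesis is due to the congruence $\s_q(n)\equiv n\bmod q-1$. The last of his three problems asks for the distribution of $\s_q(P(n))$ modulo $m$, where $P$ is a polynomial with $P(\N)\subseteq\N$.

{\sc Mauduit} and {\sc Rivat}~\cite{MR} solved this problem for $P(n)=n^2$. With {\sc Drmota}~\cite{DMR19} they proved that $\tm(n^2)$ is \emph{normal}, meaning that each word of length $\ell$ occurs with frequency $2^{-\ell}$. They conjectured the same for higher degrees. Polynomials of any degree were treated in~\cite{DMR11} for prime bases that are large in terms of the degree, and Drmota, {\sc M\"ullner}, and Rivat~\cite{DMuR} have removed the primality assumption. {\sc Spiegelhofer}~\cite{Cubes} settled the case of $\tm(n^3)$ by proving the formula in~\eqref{eq:simple} for the initial intervals $(0,y]$. His theorem is our starting point.

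M\"ullner and {\sc Shubin}~\cite[end of Section~1]{MS} report a recent preprint that claims a full solution of Gelfond's third problem. We have not seen that preprint. We do not use it, and we claim no priority for the case of initial intervals.

Our concern is the distribution on much thinner sets. In a short interval, the polynomial $n\mapsto P(x+n)$ has arbitrarily many times more digits than the summation variable. Nothing can be assumed about the digits of its lower coefficients, and there is no average over $x$. We are not aware of an earlier proof of~\eqref{eq:simple}, even with squares in place of cubes.

We also treat sparse arithmetic progressions. {\sc Fouvry} and Mauduit~\cite{FM} proved a theorem of Bombieri--Vinogradov type for $\tm$, and Spiegelhofer~\cite{Level} reached the optimal level of distribution $1$. {\sc Toumi}~\cite{Toumi} extended this to other bases and moduli, and M\"ullner and Shubin~\cite{MS} to several bases and to automatic sequences. These results concern the argument $P(n)=n$. We obtain level $1$ in every degree $d\ge2$.

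\section{The main results}
In the first two theorems, $q,m\ge2$ are integers with $\gcd(m,q-1)=1$, and $P$ is a polynomial of degree $d\ge2$ with $P(\N)\subseteq\N$.

\begin{theorem}\label{thm:short}
Let $\ell\ge1$. There is a constant $C=C(q,m,P,\ell)$ with the following property. For all real $A\ge2$, all integers $y\ge1$ and $0\le x\le y^A$, and all $c_0,\dots,c_{\ell-1}\in\Z$,
\[
\Bigl\lvert\#\bigl\{x<n\le x+y:\s_q(P(n+i))\equiv c_i\bmod m\text{ for }0\le i<\ell\bigr\}-\frac y{m^\ell}\Bigr\rvert
\le Cy^{1-A^{-CA}}.
\]
\end{theorem}

A fixed value of $A$ gives~\eqref{eq:simple}. The choice $A=\log\log x/(2C\log\log\log x)$ gives $A^{CA}\le\sqrt{\log x}$ for large $x$. Hence the error is $o(y)$ as $x\to\infty$, uniformly for
\begin{equation}\label{eq:range}
y\ge x^{2C\log\log\log x/\log\log x}.
\end{equation}

\begin{theorem}\label{thm:level}
For each $\varepsilon\in(0,1)$ there are $c>0$ and $C$, depending on $q,m,P,\varepsilon$, such that for all $x\ge1$ and $c_0\in\Z$,
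\[
\sum_{1\le b\le x^{1-\varepsilon}}\ \max_{\substack{a\in\Z\\0\le y\le x}}
\Bigl\lvert\#\bigl\{0\le n<y:n\equiv a\bmod b,\ \s_q(P(n))\equiv c_0\bmod m\bigr\}-\frac y{bm}\Bigr\rvert\le Cx^{1-c}.
\]
\end{theorem}

We pass to exponential sums and let the polynomial vary. Fix $q,d\ge2$ and $\ell\ge1$. Call a polynomial $P$ of degree $d$ \emph{$(N,A)$-admissible} if $P(\Z)\subseteq\Z$ and $0\le P(n)\le N^A$ for all integers $1\le n<N+\ell$. Then $d!P$ has integer coefficients, and we denote its leading coefficient by $\Lambda(P)$. For $\alpha\in\R^\ell$ and $\xi\in\R$, set
\[
S\eqdef\frac1N\sum_{1\le n\le N}\e\Bigl(\xi n+\sum_{0\le i<\ell}\alpha_i\,\s_q\bigl(P(n+i)\bigr)\Bigr),
\qquad
\sigma\eqdef\max_{0\le i<\ell}\lVert(q-1)\alpha_i\rVert.
\]

\begin{theorem}\label{thm:uniform}
There is a constant $C=C(q,d,\ell)$ such that
\begin{equation}\label{eq:S}
\lvert S\rvert\le CN^{-\sigma^2A^{-CA}}
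\end{equation}
for all $N\ge1$, $A\ge2$, $\alpha$, $\xi$, and all $(N,A)$-admissible $P$ whose leading coefficient has absolute value at most $N^{1/30}$.
\end{theorem}

All three theorems are deduced in Section~\ref{sec:deduce} from the following statement.

\begin{proposition}\label{prp:main}
Let $0<\delta\le1/100$. There is a constant $C=C(q,d,\ell,\delta)$ with the following property. For each $N\ge1$ and $A\ge2$ there is a set $\Xi$ of at most $N^\delta$ real numbers, with
\begin{equation}\label{eq:Xisize}
N^{-1/4}\le\lvert\vartheta\rvert\le N^{-1/20}\qquad(\vartheta\in\Xi),
\end{equation}
such that~\eqref{eq:S} holds for all $\alpha,\xi$ and all $(N,A)$-admissible $P$ satisfying
\begin{equation}\label{eq:hyp}
\lVert\Lambda(P)\vartheta\rVert\ge N^{-1/2}\qquad(\vartheta\in\Xi).
\end{equation}
\end{proposition}

\subsection{Notation}
We have $0\in\N$. We write $\e(x)=\exp(2\pi ix)$, $\{x\}$ for the fractional part, and $\lVert x\rVert$ for the distance to the nearest integer. We put $[N]=\{1,\dots,N\}$, and $\E$ denotes the average over a finite set. For $\cA\subseteq\Z$, the set $t\cA$ consists of the sums of $t$ elements of $\cA$, with repetition allowed, and $0\cA=\{0\}$. The digit at index $j\ge0$ of any integer $u$ is $\lfloor u/q^j\rfloor\bmod q$.

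Let $\cP$ be the space of real polynomials
\[\Psi(n,Y)=\sum_{p\ge1,\ l\ge0,\ p+l\le d}\Psi_{p,l}\,n^lY^p.\]
In Sections~\ref{sec:lemmas}--\ref{sec:elim}, implied constants depend at most on $q,d,\ell,\delta$. They never depend on $A$ or $P$.

\subsection{Description of the proof}
\subsubsection{Overview}
We follow the plan of~\cite{Level,Cubes}: remove most digits by repeated use of the Cauchy--Schwarz inequality, and then estimate a correlation of the remaining ones. In~\cite{Cubes} the problem is first made linear. We remove digits from the polynomial directly.

Group the digits into blocks, which are the digits in a large base $Q=q^\kappa$. Replace $n$ by
\[n+Y\sum_{a\in\cA}y_aQ^a,\qquad0\le y_a<Q.\]
By Taylor's formula, block $j$ of the value of $P$ is essentially independent of $y_a$ if, for each $p\ge1$, the number $P^{(p)}(n)Y^p/p!$ has zero digits near the positions $j-a-(p-1)\cA$. We want every block, apart from a few, to be independent of some $y_a$. There are about $A\log_qN$ digits, while a choice of $Y$ can prescribe only a small multiple of $\log_qN$ digits. So the same zeros have to serve many blocks.

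\subsubsection{The three main steps}
\begin{itemize}
\item[I.] \emph{Covering} (Section~\ref{sec:cover}). We find sets $\cA$ and $Z$ such that $Z+\cA$ contains all positions, although the sets $Z-(p-1)\cA$ are sparse. Sets with many differences and few multiple sums were constructed by {\sc Haight}~\cite{Haight} and {\sc Ruzsa}~\cite{Ruzsa}. We need $\cA$ to be small, and use discrete simplices, as in the example of {\sc Hennecart}, {\sc Robert}, and {\sc Yudin}~\cite{HRY}.
\item[II.] \emph{Dilation} (Section~\ref{sec:dilate}). We construct a probability measure on pairs $(n,Y)$ that produces the required zeros and keeps $n+hY$ almost uniformly distributed. This must work for arbitrary coefficients. We adapt two ideas from {\sc Maynard}'s work on fractional parts of polynomials~\cite{Maynard}: an increment argument, and the fact that rationals with many different denominators have many different sums.
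\item[III.] \emph{Elimination} (Section~\ref{sec:elim}). After one application of Cauchy--Schwarz for each $a\in\cA$, only a few low blocks remain. The conditions from step~II have degree less than $d$ in $n$. This allows us to control the remaining blocks by the leading coefficient of $P$ alone.
\end{itemize}

\section{Lemmas}\label{sec:lemmas}
We collect Weyl estimates, two standard inequalities, a carry lemma, and a bound for correlations of the sum of digits.

The first lemma is Proposition~4.3 and Lemma~4.5 of {\sc Green} and {\sc Tao}~\cite{GT}, written in the monomial basis. The case $l=0$ of (ii) follows from the other cases by evaluating $\varphi$ at one of the given points.

\begin{lemma}\label{lem:weyl}
There is a constant $C_0=C_0(d)\ge1$ with the following property. Let $\varphi(n)=\sum_{l\le d}\varphi_ln^l$ be a real polynomial, $B\ge2$, and $M\ge B^{C_0}$ an integer.
\begin{enumerate}
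\item[(i)] If $\lvert\E_{n\in[M]}\e(\varphi(n))\rvert\ge1/B$, then some positive integer $b\le B^{C_0}$ satisfies $\lVert b\varphi_l\rVert\le B^{C_0}M^{-l}$ for $1\le l\le d$.
\item[(ii)] Let $0<\zeta\le1/(8B)$. If $\lVert\varphi(n)\rVert\le\zeta$ for at least $M/B$ integers $n\in[M]$, then some positive integer $b\le B^{C_0}$ satisfies $\lVert b\varphi_l\rVert\le\zeta B^{C_0}M^{-l}$ for $0\le l\le d$.
\end{enumerate}
\end{lemma}

\begin{corollary}\label{cor:weyl}
There is a constant $C_1=C_1(d)\ge1$ with the following property. Let $\Psi\in\cP$, $B\ge2$, and $N\ge H\ge B^{C_1}$. If
$\E_{n\in[N]}\lvert\E_{Y\in[H]}\e(\Psi(n,Y))\rvert\ge1/B$,
then some positive integer $b\le B^{C_1}$ satisfies $\lVert b\Psi_{p,l}\rVert\le B^{C_1}N^{-l}H^{-p}$ for all $p,l$.
\end{corollary}
\begin{proof}
The inner average has modulus at least $1/(2B)$ for at least $N/(2B)$ values of $n$. Put $B'=(2B)^{C_0}$. By Lemma~\ref{lem:weyl}(i) and the pigeonhole principle, there is a single $b_0\le B'$ such that
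\[\Bigl\lVert b_0\sum_l\Psi_{p,l}n^l\Bigr\rVert\le B'H^{-p}\qquad(1\le p\le d)\]
for at least $N/(2BB')$ values of $n$. If $C_1$ is large, Lemma~\ref{lem:weyl}(ii) applies to each of these $d$ polynomials. Take for $b$ the product of $b_0$ and the $d$ resulting integers.
\end{proof}

The next inequality is the usual bound by a box norm. It follows by applying Cauchy--Schwarz once for each variable; the step for $y_a$ removes all copies of $F_a$.

\begin{lemma}\label{lem:box}
Let $\cS,\cA$ be finite nonempty sets. Let $F$ and $F_a$ $(a\in\cA)$ be functions on $\cS^\cA$ bounded by $1$, where $F_a$ does not depend on $y_a$. Then
\[\Bigl\lvert\E_yF(y)\prod_{a\in\cA}F_a(y)\Bigr\rvert^{2^{\lvert\cA\rvert}}\le\E_{y,y'}\prod_{\omega\subseteq\cA}\mathcal C^{\lvert\omega\rvert}F(y^\omega).\]
Here $\mathcal C$ is complex conjugation, and $y^\omega$ has coordinates $y'_a$ for $a\in\omega$ and $y_a$ for $a\notin\omega$.
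\end{lemma}

\begin{lemma}[Erd\H os--Tur\'an]\label{lem:ET}
Let $x$ be a random variable in $\R/\Z$. For every arc $I$ and every integer $H\ge1$,
\[\bigl\lvert\Pr(x\in I)-\lvert I\rvert\bigr\rvert\ll\frac1H+\sum_{1\le v\le H}\frac{\lvert\E\e(vx)\rvert}v.\]
\end{lemma}

Our carry lemma makes no assumption on the coefficients. This matters because $P(n)$ may contain long runs of equal digits for every $n\in[N]$.

\begin{lemma}\label{lem:carry}
Let $\varphi$ be a real polynomial of degree at most $d$, and $2\le Q\le N$. The number of $n\in[N]$ for which some integer $n'$ satisfies
\[\lvert n-n'\rvert\le N^{1/2}\quad\text{and}\quad\bigl\lvert\{\varphi(n)\}-\{\varphi(n')\}\bigr\rvert\ge1-1/Q\]
is $O\bigl(NQ^{-1/(4C_0)}\bigr)$.
\end{lemma}
\begin{proof}
We may assume that $Q$ is large and that there are at least $NQ^{-1/(4C_0)}$ such $n$. For each pair $n,n'$ we have $\lVert\varphi(n)\rVert,\lVert\varphi(n')\rVert\le1/Q$. Lemma~\ref{lem:weyl}(ii) gives a decomposition $\varphi=\rho+\tau$ into polynomials, where $b\rho$ has integer coefficients for some $1\le b\le Q^{1/4}$, and $\tau\ll Q^{-3/4}$ on $[-2N,2N]$.

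The numbers $\rho(n),\rho(n')$ are multiples of $1/b$ within $O(Q^{-3/4})$ of an integer, so they are integers. Therefore exactly one of $\tau(n),\tau(n')$ is negative. So $\tau\ne0$, and $n$ lies within $N^{1/2}$ of a real zero of $\tau$. This leaves $O(N^{1/2})$ values of $n$.
\end{proof}

The last lemma takes the place of the Gowers norm estimates of {\sc Konieczny}~\cite{Konieczny} and Toumi~\cite{Toumi}. It applies to fixed shifts.

\begin{lemma}\label{lem:corr}
Let $\s^*(u)$ be the sum of the digits of $u$ with indices in $[\lambda_0,\lambda_1)$. Let $t_0=0,t_1,\dots,t_{R-1}$ be integers, $\beta_0,\dots,\beta_{R-1}\in\R$, and $w$ an integer with $q^w\ge2R$. Suppose that $[\lambda_0,\lambda_1)$ contains $V$ disjoint intervals $[j,j+2w+2)$, $j\in\N$, such that
\begin{equation}\label{eq:good}
\lfloor t_\nu/q^j\rfloor\not\equiv0,-1\bmod q^w\qquad(1\le\nu<R).
\end{equation}
Then, with $\sigma_0=\lVert(q-1)\beta_0\rVert$,
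\[\Bigl\lvert\E_{0\le u<q^{\lambda_1}}\e\Bigl(\sum_\nu\beta_\nu\s^*(u+t_\nu)\Bigr)\Bigr\rvert\le\exp\Bigl(-\frac{\sigma_0^2V}{2q^{w+2}}\Bigr).\]
\end{lemma}
\begin{proof}
Reduce the $t_\nu$ modulo $q^{\lambda_1}$. Split each interval into its \emph{head} $[j,j+w+2)$ and its \emph{tail}, formed by the other $w$ indices. Call the interval \emph{closed} if, for every $\nu$, the tail contains an index at which the digits of $u$ and $t_\nu$ do not add up to $q-1$. In the addition $u+t_\nu$, the carry leaving such an index does not depend on lower digits. The intervals are closed independently of each other, each with probability at least $1-Rq^{-w}\ge1/2$.

Fix the digits of $u$ in all tails, and then all other digits outside the heads of closed intervals. Each digit of each $u+t_\nu$ now depends on at most one of the remaining heads. The exponential is thus a constant times a product of unimodular functions $\phi(z)$, one for each closed interval, where $z\in[0,q^{w+2})$ is the value of its head.

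Consider one such factor, with the other heads fixed. Let $z_1=q^w-1$ and $z_2=q^{w+1}-1$. For $\nu\ge1$, the residue of $\lfloor(u+t_\nu)/q^j\rfloor$ modulo $q^w$ is the same for $z=z_1$ and $z=z_2$. By~\eqref{eq:good} it is not $-1$. So passing from $z$ to $z+1$ changes $\s^*(u+t_\nu)$ by the same amount in both cases. For $\nu=0$ the two changes are $1-(q-1)w$ and $1-(q-1)(w+1)$. Hence
\[\frac{\phi(z_1+1)}{\phi(z_1)}=\e\bigl((q-1)\beta_0\bigr)\frac{\phi(z_2+1)}{\phi(z_2)}.\]
As $\lvert1-\e(x)\rvert\ge4\lVert x\rVert$, some $z\in\{z_1,z_2\}$ has $\lvert\phi(z+1)-\phi(z)\rvert\ge2\sigma_0$. Then $\lvert\phi(z+1)+\phi(z)\rvert\le2-\sigma_0^2$, and so $\lvert\E\phi\rvert\le1-\sigma_0^2q^{-w-2}$. Averaging over the fixed digits gives the bound $(1-\sigma_0^2q^{-w-2}/2)^V$.
\end{proof}

\section{Covering the digit positions}\label{sec:cover}
\begin{proposition}\label{prp:cover}
Let $r\ge2$, $D=64^r$, and $J\ge(r+1)D$ be integers. There are a set $\cA_0\subseteq[D]$ of size $r$ and a finite set $Z\subseteq\Z$ such that
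\[[J]\subseteq Z+\cA_0\qquad\text{and}\qquad\lvert Z-t\cA_0\rvert\ll\frac{J\log r}r\quad(0\le t<d).\]
\end{proposition}
\begin{proof}
There are at most $2^r\binom{3r+2}r\le2^{4r+2}<D$ vectors $\lambda\in\Z^r$ with $\sum\lvert\lambda_i\rvert\le2r+2$. For each nonzero one, a random $(a_1,\dots,a_r)\in[D]^r$ satisfies $\sum\lambda_ia_i=0$ with probability at most $1/D$. So we may choose $\cA_0=\{a_1,\dots,a_r\}$ satisfying none of these relations.

Put $L=\binom{2r-1}{r-1}$ and $\mathcal W=\cA_0-r\cA_0$. Counting multisets gives
\[\lvert(r+t)\cA_0\rvert\le\binom{2r+t-1}{r-1}\le2^tL.\]
On the other hand, the numbers $a_i-\sum_{j\ne i}\lambda_ja_j$, where $\lambda_j\ge0$ and $\sum_{j\ne i}\lambda_j=r$, are all distinct. Hence
\[\lvert\mathcal W\rvert\ge r\binom{2r-2}{r-2}=\frac{r(r-1)}{2r-1}L\ge\frac{rL}3.\]

The interval $[1-D,J+rD]$ contains at most $2J$ integers, and it contains $j-\mathcal W$ for each $j\in[J]$. In particular $\lvert\mathcal W\rvert\le2J$. Choose $s=\lceil2dJ\log r/\lvert\mathcal W\rvert\rceil$ integers $x_i$ from this interval, uniformly and independently. A given $j\in[J]$ lies in none of the sets $x_i+\mathcal W$ with probability at most $(1-\lvert\mathcal W\rvert/(2J))^s\le r^{-d}$. Fix a choice that leaves at most $Jr^{-d}$ elements of $[J]$ uncovered.

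Let $Z$ consist of the sets $x_i-r\cA_0$ and of the points $j-a_1$ for uncovered $j$. Then $[J]\subseteq Z+\cA_0$, and $\lvert Z-t\cA_0\rvert\le s2^tL+Jr^{t-d}\ll J\log r/r$ for $t<d$.
\end{proof}

\section{Choosing the dilation}\label{sec:dilate}
\subsection{Statement of the result}
\begin{proposition}\label{prp:measure}
Let $0<\gamma\le1/4$. There are $\eta\in(0,\gamma/10]$ and $N_0$, depending only on $d$ and $\gamma$, with the following property. Let $N\ge N_0$, $k\ge1$, and $K$ be integers such that
\begin{equation}\label{eq:K}
K\ge\exp\bigl((\log N)^{1-\eta}\bigr),\qquad K^k\le N^\eta.
\end{equation}
Let $\psi_1,\dots,\psi_k\in\cP$ and $\Theta=\{\theta\in\Z^k:\lVert\theta\rVert_\infty<K\}$, so that $\lvert\Theta\rvert\le N^{2\eta}$. Then there are a set $\cY$ of at least $N^{\gamma/2}$ integers in $[1,N^\gamma]$ and a probability measure $\mu$ on $[N]\times\cY$ such that the following hold.
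\begin{enumerate}
\item[(a)] The density of $\mu$ relative to the uniform probability measure has the form $\sum_{\theta\in\Theta}c_\theta\e(\theta\cdot\psi(n,Y))$, with $\lvert c_\theta\rvert\le2$.
\item[(b)] For each $j$ we have $\mu\bigl(\lVert\psi_j\rVert>K^{-1/3}\bigr)\ll K^{-1/3}$.
\item[(c)] For each integer $0\le h\le N^{1/4}$ and each $F:\Z\to\mathbb C$ bounded by $1$,
\[\int F(n+hY)\dmu=\E_{n\in[N]}F(n)+O(1/K).\]
\end{enumerate}
\end{proposition}

The density will be a product of Fej\'er kernels. We have to choose $\cY$ so that the frequencies $\theta$ for which $\e(\theta\cdot\psi)$ is not almost constant contribute little in total.

Throughout this section, put
\[\varepsilon=\frac1{10C_1},\quad\Delta=K^k,\quad B_0=K^{1/\varepsilon},\quad B_1=\Delta^{1/\varepsilon},\quad X_0=N^\gamma.\]
We take $\eta<\varepsilon^2/40$ so small that each quantity denoted by $\Delta^{O(1)}$ below is at most $X_0^{1/10}$. This is possible because the exponents depend only on $d$. We take $N$ large, and note that $k\le\log N\le K^{1/2}$.

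\subsection{Frequencies close to rationals}
For $\tau\in\cP$ and $X>0$, let $\lvert\tau\rvert_X=\max_{p,l}\lvert\tau_{p,l}\rvert N^lX^p$. Since $p\ge1$, we have $\lvert\tau\rvert_{X'}\le(X'/X)\lvert\tau\rvert_X$ for $X'\le X$.

Call $\theta\in\Theta$ \emph{major} if $\theta\cdot\psi=\rho_\theta+\tau_\theta$ in $\cP$, where the coefficients of $\rho_\theta$ are rational with a common denominator at most $X_0^{1/10}$, and $\lvert\tau_\theta\rvert_{X_0}\le X_0^{1/10}$. The coefficients of $\tau_\theta$ are then at most $X_0^{-9/10}$ in absolute value, so the decomposition is unique. For the same reason,
\begin{equation}\label{eq:rel}
\sum_i\lambda_i\theta_i=0\quad\Longrightarrow\quad\sum_i\lambda_i\rho_{\theta_i}=0\ \text{ and }\ \sum_i\lambda_i\tau_{\theta_i}=0,
\end{equation}
provided that the $\theta_i$ are major, the integers $\lambda_i$ satisfy $\sum\lvert\lambda_i\rvert\le X_0^{1/10}$, and all the $\rho_{\theta_i}$ have a common denominator at most $X_0^{1/10}$.

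For an integer $g\ge1$, let $\Gamma_g$ be the group of $\rho\in\cP$ such that $\rho(n,gY)$ has integer coefficients. Its elements have the common denominator $g^d$. If $b\rho\in\Gamma_g$, then $\rho\in\Gamma_{gb}$. For major $\theta$, let $b_g(\theta)$ be the order of $\rho_\theta$ in $\cP/\Gamma_g$. We first show that few orders occur; compare~\cite{Maynard}.

\begin{lemma}\label{lem:few}
Let $g\le\Delta^{3/\varepsilon}$ and $B_0\le B\le2B_1$. The set $\cD$ of integers $b\le B$ of the form $b_g(\theta)$ has at most $B^\varepsilon$ elements.
\end{lemma}
\begin{proof}
Suppose that $\lvert\cD\rvert>B^\varepsilon$. Choose a positive integer $e_0$ maximizing $e_0^{\varepsilon/2}\#\{b\in\cD:e_0\mid b\}$, and put $\cD'=\{b\in\N:e_0b\in\cD\}$. Then $e_0\le B$, so $\lvert\cD'\rvert>B^{\varepsilon/2}$. By maximality, each $e\ge1$ divides at most $e^{-\varepsilon/2}\lvert\cD'\rvert$ elements of $\cD'$. Let $\cD''$ consist of the elements of $\cD'$ that exceed $\lvert\cD'\rvert/2$; these form at least half of $\cD'$. A uniformly random $b\in\cD''$ therefore satisfies
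\begin{equation}\label{eq:spread}
b\ge B^{\varepsilon/2}/2,\qquad\Pr(e\mid b)\le2e^{-\varepsilon/2}\quad(e\ge1).
\end{equation}
For $b\in\cD''$, choose $\theta(b)$ with $b_g(\theta(b))=e_0b$. Then $e_0\rho_{\theta(b)}$ has order $b$ modulo $\Gamma_g$.

Let $s=\lceil24\varepsilon^{-2}\log\Delta/\log B\rceil$, so that $s\ll k$ and $B^s=\Delta^{O(1)}$. Choose $b_1,\dots,b_{2s}\in\cD''$ uniformly and independently. A sum of $s$ elements of $\Theta$ takes at most $(2sK+1)^k\le\Delta^2$ values. By Cauchy--Schwarz, the event
\begin{equation}\label{eq:collision}
\theta(b_1)+\dots+\theta(b_s)=\theta(b_{s+1})+\dots+\theta(b_{2s})
\end{equation}
has probability at least $\Delta^{-2}$.

Suppose that~\eqref{eq:collision} holds. The $\rho_{\theta(b_i)}$ have a common denominator at most $g^dB^{2s}=\Delta^{O(1)}$, so~\eqref{eq:rel} gives $\sum\pm e_0\rho_{\theta(b_i)}=0$. Thus each $b_i$ divides the least common multiple of the others. It follows that $\lcm(b_1,\dots,b_{2s})^2$ divides $\prod b_i$. With $M_i=\lcm(b_1,\dots,b_{i-1})$ and $e_i=\gcd(b_i,M_i)$, we obtain
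\begin{equation}\label{eq:gcds}
\prod_{i=1}^{2s}e_i=\frac{\prod b_i}{\lcm(b_1,\dots,b_{2s})}\ge\Bigl(\prod b_i\Bigr)^{1/2}\ge\bigl(B^{\varepsilon/2}/2\bigr)^s.
\end{equation}

We show that~\eqref{eq:gcds} is unlikely. Let $\upsilon=\varepsilon^2/40$. By~\eqref{eq:spread}, the expectation of $e_i^{\varepsilon/2}$ given $b_1,\dots,b_{i-1}$ is at most
\[
2\#\{e\le B:e\mid M_i\}\le2B^\upsilon\prod_{\substack{p\mid M_i\\p\text{ prime}}}(1-p^{-\upsilon})^{-1}
\le B^\upsilon\exp\bigl(O((\log N)^{1-\upsilon})\bigr)\le B^{2\upsilon}.
\]
Here we used that $M_i\le N$ has $O(\log N)$ prime factors, and then~\eqref{eq:K} with $\eta<\upsilon$. By Markov's inequality,~\eqref{eq:gcds} has probability at most
\[B^{4\upsilon s}\bigl(B^{\varepsilon/2}/2\bigr)^{-s\varepsilon/2}\le B^{-s\varepsilon^2/8}\le\Delta^{-3}.\]
This contradiction proves the lemma.
\end{proof}

\subsection{An increment argument}
The set $\cY$ will consist of the multiples of some $g$ up to some $X$. Relative to a pair $(g,X)$, define the \emph{height}
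\[\hgt(\theta)\eqdef\max\bigl(b_g(\theta),\lvert\tau_\theta\rvert_X\bigr)\]
for major $\theta$, and $\hgt(\theta)=\infty$ otherwise. Call $\theta$ \emph{trivial} if it is major, $b_g(\theta)=1$, and $\lvert\tau_\theta\rvert_X\le1/K$. Put
\[W(\theta)\eqdef\prod_{j=1}^k\Bigl(1-\frac{\lvert\theta_j\rvert}K\Bigr),\qquad T(g,X)\eqdef\sum_{\theta\text{ trivial}}W(\theta).\]
We have $1\le T(g,X)\le\sum_\theta W(\theta)=\Delta$. Replacing $g$ by a multiple, or decreasing $X$, does not decrease $T$.

\begin{lemma}\label{lem:increment}
There is a pair $(g,X)$ with $g\le\Delta^{3/\varepsilon}$ and $X_0\Delta^{-10/\varepsilon}\le X\le X_0$ such that every $\theta$ of height at most $B_0$ is trivial, and
\begin{equation}\label{eq:mass}
\sum_{\hgt(\theta)\le B}W(\theta)\le B^{2\varepsilon}T(g,X)\qquad(B_0\le B\le2B_1).
\end{equation}
\end{lemma}
\begin{proof}
Start from $(1,X_0)$, and make the following moves, in any order, as long as one is available.
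\begin{enumerate}
\item If a major $\theta$ has $1<b_g(\theta)\le B_0$, replace $g$ by $g\,b_g(\theta)$.
\item If a major $\theta$ has $b_g(\theta)=1$ and $1/K<\lvert\tau_\theta\rvert_X\le B_0$, replace $X$ by $X/B_0^2$.
\item If $T(gb,X/(BK))>B^\varepsilon T(g,X)$ for some $B\in[B_0,2B_1]$ and some positive integer $b\le B$, replace $(g,X)$ by $(gb,X/(BK))$.
\end{enumerate}

Since $1\le T\le\Delta$, the product of the numbers $B$ used in moves of type~3 is at most $\Delta^{1/\varepsilon}$. Together these moves multiply $g$ by at most $\Delta^{1/\varepsilon}$ and divide $X$ by at most $\Delta^{2/\varepsilon}$.

We show by induction that $g\le\Delta^{3/\varepsilon}$ at all times. If this holds before a move, then $g=\Delta^{O(1)}$ after it. Let $\theta_1,\dots,\theta_t$ be the frequencies used so far in moves of type~1, and $b_1,\dots,b_t$ their orders when they were used. Then $t\ll\log N$, and all $\rho_{\theta_i}$ lie in the current $\Gamma_g$. We claim that the sums $\sum\lambda_i\theta_i$ with $0\le\lambda_i<b_i$ are distinct. Otherwise~\eqref{eq:rel} gives a nontrivial relation $\sum\lambda_i\rho_{\theta_i}=0$ with $\lvert\lambda_i\rvert<b_i$. Take the last $i$ with $\lambda_i\ne0$, and let $g_i$ be the value of $g$ just before $\theta_i$ was used. All earlier terms lie in $\Gamma_{g_i}$, so $b_i\mid\lambda_i$, which is impossible. The claim gives
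\[b_1\cdots b_t\le(2tB_0K+1)^k\le(B_0K^2)^k\le\Delta^{2/\varepsilon}.\]
Hence $g\le\Delta^{3/\varepsilon}$ after the move. This also bounds the number of moves of type~1.

Suppose that $4k$ moves of type~2 occur, using frequencies $\theta_1,\dots,\theta_{4k}$ at the values $X_1>\dots>X_{4k}$ of $X$. Let $\lvert\lambda_i\rvert<K$ be integers, not all zero, and let $i$ be the last index with $\lambda_i\ne0$. Then $\lvert\lambda_i\tau_{\theta_i}\rvert_{X_i}>1/K$, whereas
\[\Bigl\lvert\sum_{j<i}\lambda_j\tau_{\theta_j}\Bigr\rvert_{X_i}\le KB_0\sum_{j<i}\frac{X_i}{X_j}\le\frac{2K}{B_0}<\frac1K.\]
By~\eqref{eq:rel}, the sums $\sum\lambda_i\theta_i$ with $0\le\lambda_i<K$ are therefore distinct. This gives $K^{4k}\le(8kK^2+1)^k$, which is false. So there are fewer than $4k$ moves of type~2, and they divide $X$ by at most $B_0^{8k}=\Delta^{8/\varepsilon}$.

The process thus stops, at a pair $(g,X)$ in the stated range. As no move of type~1 or~2 is available, every $\theta$ of height at most $B_0$ is trivial. If $\hgt(\theta)\le B$ and $b_g(\theta)=b$, then $\theta$ is trivial for $(gb,X/(BK))$. As no move of type~3 is available, these $\theta$ have total weight at most $B^\varepsilon T(g,X)$ for each $b$. Lemma~\ref{lem:few} now gives~\eqref{eq:mass}.
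\end{proof}

\subsection{Finishing the proof of Proposition~\ref{prp:measure}}
Take $(g,X)$ from Lemma~\ref{lem:increment}. Put $T=T(g,X)$, $H=\lfloor X/g\rfloor\ge X_0^{1/2}$, and $\cY=\{g,2g,\dots,Hg\}$. Let
\[E(\theta)\eqdef\sup_{h,F}\bigl\lvert\E_{n\in[N]}\E_{Y\in\cY}\e(\theta\cdot\psi(n,Y))F(n+hY)\bigr\rvert,\]
with $h$ and $F$ as in (c). We claim that
\begin{equation}\label{eq:Etheta}
E(\theta)\ll\min\bigl(\hgt(\theta),B_1\bigr)^{-10\varepsilon}.
\end{equation}

We may assume that $B\eqdef4/E(\theta)\le B_1$. Write $\Psi=\theta\cdot\psi$, and choose $h,F$ for which the average has modulus at least $2/B$. Replacing $n$ by $n-hY$ in the summand changes the average by at most $2hX/N\le2N^{-1/2}\le1/B$. Therefore
\[\E_{n\in[N]}\bigl\lvert\E_{Y\in[H]}\e\bigl(\Psi(n-hgY,gY)\bigr)\bigr\rvert\ge1/B.\]
Since $B^{C_1}\le\Delta^{O(1)}\le H$, Corollary~\ref{cor:weyl} applies. It gives $\Psi(n-hgY,gY)=\rho'+\tau'$ in $\cP$, where $b\rho'$ has integer coefficients for some $b\le B^{C_1}$, and $\lvert\tau'\rvert_H\le B^{C_1}$.

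Substitute $(n+hY,Y/g)$ for $(n,Y)$. Using $hX\le N$ and $X/g\le2H$, we obtain $\Psi=\rho+\tau$ with $b\rho\in\Gamma_g$ and $\lvert\tau\rvert_X\ll B^{C_1}$. Both $bg^d$ and $\lvert\tau\rvert_{X_0}$ are at most $\Delta^{O(1)}$. So $\theta$ is major and $\hgt(\theta)\ll B^{C_1}$, which proves~\eqref{eq:Etheta}.

Nontrivial frequencies have height greater than $B_0$. Splitting the heights up to $B_1$ into dyadic ranges and using~\eqref{eq:mass}, we get
\begin{equation}\label{eq:nontrivial}
\sum_{\theta\text{ not trivial}}W(\theta)E(\theta)\ll B_0^{-8\varepsilon}T+\Delta B_1^{-10\varepsilon}\ll T/K.
\end{equation}
For trivial $\theta$ we have $\e(\theta\cdot\psi)=1+O(1/K)$ on $[N]\times\cY$.

Let $\Phi_K(x)=\sum_{\lvert v\rvert<K}(1-\lvert v\rvert/K)\e(vx)$ be the Fej\'er kernel, which satisfies $0\le\Phi_K(x)\le1/(4K\lVert x\rVert^2)$. Put
\[\Pi\eqdef\prod_{j=1}^k\Phi_K(\psi_j)=\sum_{\theta\in\Theta}W(\theta)\e(\theta\cdot\psi).\]
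By~\eqref{eq:nontrivial},
\[\E_{n,Y}\Pi(n,Y)F(n+hY)=T\bigl(\E_{n\in[N]}F(n)+O(1/K)\bigr).\]
In particular $\E\Pi=T(1+O(1/K))\ge1/2$. Let $\mu$ have density $\Pi/\E\Pi$. Then (a) and (c) hold. If $\lVert\psi_j\rVert>K^{-1/3}$, then $\Phi_K(\psi_j)\le K^{-1/3}$. The product of the other $k-1$ kernels has mean at most $\sum_\theta W(\theta)E(\theta)\ll T$. This proves (b).\qed

\section{Eliminating all but a few blocks}\label{sec:elim}
In this section we prove Proposition~\ref{prp:main}.

\subsection{Choosing the parameters}
Let $\gamma=\delta/(C_0+2)$, and take $\eta$ from Proposition~\ref{prp:measure}. With a large constant $C_2=C_2(d,\ell,\delta)$, set
\[
\begin{aligned}
r&=\lceil C_2A\log A\rceil,&D&=64^r,&R&=2^{r+1}\ell,&G&=\lceil100DR/\eta\rceil,\\
J&=\lceil16AG\rceil,&\kappa&=\Bigl\lfloor\frac{\log_qN}{15G}\Bigr\rfloor,&Q&=q^\kappa,&K&=Q^{6d+9}.
\end{aligned}
\]
We take $C_2$ large enough that $r\ge2$ and $D\ge6d+10$. The numbers $r,D,R,G$ are at most $J$, and $J\le\exp(O(r))$.

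If $N$ is bounded, or if $J>(\log N)^{\eta/2}$, then $\log N\le A^{CA}$ for a suitable $C$. In that case~\eqref{eq:S} is trivial and we take $\Xi=\emptyset$. So assume that $N$ is large and $J\le(\log N)^{\eta/2}$. Then
\begin{equation}\label{eq:sizes}
Q\ge\exp\bigl((\log N)^{1-\eta}\bigr),\qquad N^{1/16}\le Q^{G-3},\qquad Q^G\le N^{1/15},\qquad Q^{7DR}\le N^\eta.
\end{equation}
In particular $Q^J>N^A$, and $J$ is smaller than any fixed positive power of $Q$.

Take $\cA_0$ and $Z$ from Proposition~\ref{prp:cover}, and define
\[
\cA=\cA_0\cup\{2G\},\qquad
Z'=\{z\in Z:z>2G-D,\ \lvert z-3G\rvert>2D\},\qquad
I=\{j\in\Z:\lvert j-3G\rvert\le3D\}.
\]
Every $j\in[J]\setminus I$ with $j>2G$ lies in $Z'+\cA_0$. The extra element $2G$ of $\cA$ serves to remove the lowest digits, as in~\cite{MR}.

Let $P$ be $(N,A)$-admissible. Consider the following elements of $\cP$:
\[
\psi_{i,p,z}(n,Y)\eqdef\frac{P^{(p)}(n+i)\,Y^p}{p!\,Q^z}\qquad\bigl(0\le i<\ell,\ \ 1\le p\le d,\ \ z\in Z'-(p-1)\cA\bigr).
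\]
The set $(p-1)\cA$ is a union of $p$ translates of sets $t\cA_0$ with $t<d$. So the number $k$ of these polynomials is $O(J\log r/r)$, and $K^k\le N^{O(A\log r/r)}$. The implied constant does not depend on $C_2$. We fix $C_2$ so large that $K^k\le N^\eta$ for all $A\ge2$. Let $\cY$ and $\mu$ be given by Proposition~\ref{prp:measure}.

\subsection{Discarding the blocks outside \texorpdfstring{$I$}{I}}
For $u\in\Z$ and $j\ge1$, \emph{block} $j$ of $u$ is $\blk_j(u)=\lfloor u/Q^{j-1}\rfloor\bmod Q$. For $\mathcal J\subseteq[J]$ and $n\in\Z$, put
\[
\s^{\mathcal J}(u)\eqdef\sum_{j\in\mathcal J}\s_q(\blk_j(u)),\qquad
F_{\mathcal J}(n)\eqdef\e\Bigl(\sum_{0\le i<\ell}\alpha_i\,\s^{\mathcal J}\bigl(P(n+i)\bigr)\Bigr).
\]
Let $\cS$ be the set of multiples of $d!$ in $[0,Q)$. For $y\in\cS^\cA$, let
\[h(y)\eqdef\sum_{a\in\cA}y_aQ^a<Q^{2G+1}\le N^{1/5},\]
and let $y^{(a)}$ be $y$ with the coordinate $y_a$ replaced by $0$. Proposition~\ref{prp:measure}(c) gives
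\begin{equation}\label{eq:shifted}
S=\int\E_y\,\e\bigl(\xi(n+Yh(y))\bigr)F_{[J]}\bigl(n+Yh(y)\bigr)\dmu+O(1/Q).
\end{equation}

\begin{lemma}\label{lem:discard}
For each $j\in[J]\setminus I$ there is an $a\in\cA$ such that, for all $y\in\cS^\cA$ and $0\le i<\ell$, the integers
\[u=P\bigl(n+i+Yh(y)\bigr),\qquad u'=P\bigl(n+i+Yh(y^{(a)})\bigr)\]
satisfy $\mu\bigl(\blk_j(u)\ne\blk_j(u')\bigr)\ll Q^{-1/(4C_0)}$.
\end{lemma}
\begin{proof}
If $j\le2G$, take $a=2G$. The two arguments of $P$ differ by a multiple of $d!Q^{2G}$, so $u\equiv u'\bmod Q^{2G}$.

Otherwise write $j=z+a$ with $z\in Z'$ and $a\in\cA_0$. Taylor's formula gives
\[
\frac{u-u'}{Q^j}=\sum_{p=1}^d\ \sum_{\substack{(a_1,\dots,a_p)\in\cA^p\\a\in\{a_1,\dots,a_p\}}}y_{a_1}\cdots y_{a_p}\,\psi_{i,p,j-a_1-\dots-a_p}(n,Y).
\]
Each index $j-a_1-\dots-a_p$ does lie in $Z'-(p-1)\cA$. There are at most $d(r+1)^d\le Q^{d+1}$ terms, with integer coefficients at most $Q^d$. By Proposition~\ref{prp:measure}(b), outside a set of measure $O(1/Q)$ all the $\psi$ are within $Q^{-2d-3}$ of an integer. There we have $\lVert(u-u')/Q^j\rVert\le Q^{-2}$.

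So $u/Q^{j-1}$ and $u'/Q^{j-1}$ differ by a multiple of $Q$ plus a number of modulus at most $1/Q$. If the two blocks differ, the fractional parts of these numbers differ by at least $1-1/Q$. As $Yh(y)\le N^{1/2}$, the integer $n+Yh(y)$ then has the property in Lemma~\ref{lem:carry}, for $\varphi=P(\cdot+i)/Q^{j-1}$. Apply Proposition~\ref{prp:measure}(c) to the indicator function of the integers with this property.
\end{proof}

In~\eqref{eq:shifted}, replace $\blk_j(u)$ by $\blk_j(u')$ for all $i$ and all $j\in[J]\setminus I$. The error is $O(JQ^{-1/(4C_0)})$. Each of the new factors is independent of some coordinate of $y$. The linear phase is also a product of such factors. Lemma~\ref{lem:box} and H\"older's inequality give
\begin{equation}\label{eq:CS}
\lvert S\rvert\le\bigl(\E_{y,y'}\lvert U(y,y')\rvert\bigr)^{2^{-r-1}}+O\bigl(Q^{-1/(5C_0)}\bigr),
\end{equation}
where
\[U(y,y')\eqdef\int\prod_{\omega\subseteq\cA}\mathcal C^{\lvert\omega\rvert}F_I\bigl(n+Yh(y^\omega)\bigr)\dmu.\]

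Apart from a proportion $O(r/Q)$, the pairs $(y,y')$ satisfy $y_a\ne y'_a$ for all $a$. Fix such a pair. For the $R$ indices $\nu=(\omega,i)$, put
\[u_\nu=P\bigl(n+i+Yh(y^\omega)\bigr),\qquad\beta_\nu=(-1)^{\lvert\omega\rvert}\alpha_i.\]
Choose $i_0$ with $\lVert(q-1)\alpha_{i_0}\rVert=\sigma$. Write $0$ for the index $(\emptyset,i_0)$, and let $t_\nu=u_\nu-u_0$. Then
\begin{equation}\label{eq:U}
U(y,y')=\int\e\Bigl(\sum_\nu\beta_\nu\,\s^I(u_0+t_\nu)\Bigr)\dmu.
\end{equation}

\subsection{Using the leading coefficient}
We now define $\Xi$. Let $\Xi_0$ consist of the numbers $vQ^{-3G-3D}$ with $v\in\Z$, $0<\lvert v\rvert\le Q^{7D}$, and of all numbers $Y\vartheta'+\vartheta''$, where
\begin{equation}\label{eq:thetas}
\vartheta'=\frac{v(h'-h)}{Q^{3G}}+\sum_{z\in Z'}\frac{\lambda_z}{Q^z},\qquad\vartheta''=\frac{v\iota}{Q^{3G}}.
\end{equation}
In~\eqref{eq:thetas}, $h$ and $h'$ run over $h(\cS^\cA)$, and the other variables run over the integers with
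\[1\le Y\le N^\gamma,\qquad0<\lvert v\rvert\le Q^2,\qquad\lvert\iota\rvert<\ell,\qquad\lvert\lambda_z\rvert<\ell K.\]
Put
\[\Xi\eqdef\bigl\{b\vartheta:\vartheta\in\Xi_0,\ \lvert\vartheta\rvert\ge N^{-1/4},\ b\in\Z,\ 1\le b\le N^{C_0\gamma}\bigr\}.\]
This set does not depend on $P,\alpha,\xi$, or the pair $(y,y')$.

There are at most $(2\ell K)^k\le N^{2\eta}$ choices of $(\lambda_z)$, and at most $Q^{7D}\le N^\eta$ choices of $(v,h,h',\iota)$. So $\lvert\Xi_0\rvert\le N^{2\gamma}$ and $\lvert\Xi\rvert\le N^\delta$. Since $2\ell K\le Q^D$, the sum over $z$ in~\eqref{eq:thetas} has modulus at most $Q^{2D-2G}$. Hence all elements of $\Xi_0$ have modulus at most $3N^\gamma Q^{3-G}$. By~\eqref{eq:sizes}, those of $\Xi$ have modulus at most $3N^{1/100-1/16}\le N^{-1/20}$. This proves~\eqref{eq:Xisize}.

From now on assume~\eqref{eq:hyp}. Put $x_\nu=u_\nu/Q^{3G+3D}$.

\begin{lemma}\label{lem:equi}
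\begin{enumerate}
\item[(i)] If the integers $v_\nu$ satisfy $0<\lvert\sum_\nu v_\nu\rvert\le Q^{7D}$, then $\int\e(\sum_\nu v_\nu x_\nu)\dmu\ll N^{-3\eta}$.
\item[(ii)] If $\nu\ne0$ and $v$ is an integer with $0<\lvert v\rvert\le Q^2$, then $\int\e(vt_\nu/Q^{3G})\dmu\ll N^{-3\eta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varphi$ be a polynomial of degree $l\in\{d-1,d\}$ with leading coefficient $\Lambda(P)\vartheta/l!$, where $\vartheta\in\Xi_0$ and $\lvert\vartheta\rvert\ge N^{-1/4}$. Note that $l\ge1$. We have
\begin{equation}\label{eq:minor}
\lvert\E_{n\in[N]}\e(\varphi(n))\rvert<N^{-\gamma}.
\end{equation}
Otherwise Lemma~\ref{lem:weyl}(i) would give $b\le N^{C_0\gamma}$ with $\lVert\Lambda(P)b\vartheta\rVert\le d!N^{C_0\gamma-1}<N^{-1/2}$, contrary to~\eqref{eq:hyp}.

Expand the density of $\mu$ by Proposition~\ref{prp:measure}(a). There are at most $N^{2\eta}$ terms, and $\gamma\ge10\eta$. It therefore suffices to bound each resulting average over $[N]\times\cY$ by $O(N^{-\gamma/2})$.

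(i) The polynomial $\theta\cdot\psi$ has degree less than $d$ in $n$. For each $Y$, the whole phase therefore satisfies~\eqref{eq:minor} with $l=d$ and $\vartheta=Q^{-3G-3D}\sum v_\nu$. Indeed $\lvert\vartheta\rvert\ge Q^{-15G/4}\ge N^{-1/4}$.

(ii) Let $\nu=(\omega,i)$. The phase $vt_\nu/Q^{3G}+\theta\cdot\psi$ has degree at most $d-1$ in $n$. Among the $\psi$, only those with $p=1$ contribute to the coefficient of $n^{d-1}$. This coefficient equals $\Lambda(P)(Y\vartheta'+\vartheta'')/(d-1)!$, where in~\eqref{eq:thetas} we take
\[h'=h(y^\omega),\qquad h=h(y),\qquad\iota=i-i_0,\qquad\lambda_z=\sum_{0\le i'<\ell}\theta_{i',1,z}.\]
We claim that
\begin{equation}\label{eq:lower}
\max(\lvert\vartheta'\rvert,\lvert\vartheta''\rvert)\ge Q^{-3G}/2\ge N^{-1/5}/2.
\end{equation}
There are three cases.
\begin{itemize}
\item If $\omega=\emptyset$, then $i\ne i_0$, so $\lvert\vartheta''\rvert\ge Q^{-3G}$.
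\item If $2G\in\omega$, then $\lvert h'-h\rvert\ge Q^{2G}/2$, so $\lvert\vartheta'\rvert\ge Q^{-G}/2-Q^{2D-2G}\ge Q^{-3G}$.
\item If $\emptyset\ne\omega\subseteq\cA_0$, then $v(h'-h)$ is a nonzero integer of modulus less than $Q^{D+3}$. In $Q^{3G}\vartheta'$, the terms with $z<3G-2D$ add a multiple of $Q^{2D}$, which leaves a nonzero integer. All other $z\in Z'$ exceed $3G+2D$, and these contribute at most $2\ell KQ^{-2D}\le1/2$.
\end{itemize}
This proves~\eqref{eq:lower}. If two integers $Y\in[1,N^\gamma]$ had $\lvert Y\vartheta'+\vartheta''\rvert<N^{-1/4}$, we would get $\lvert\vartheta'\rvert<2N^{-1/4}$ and $\lvert\vartheta''\rvert<3N^{\gamma-1/4}$, contradicting~\eqref{eq:lower}. So~\eqref{eq:minor} applies for all but at most one $Y\in\cY$. The average is thus at most $N^{-\gamma}+1/\lvert\cY\rvert\ll N^{-\gamma/2}$ in modulus.
\end{proof}

\subsection{Estimating the remaining correlation}
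We first show that $u_0$ in~\eqref{eq:U} may be replaced by an independent uniform variable:
\begin{equation}\label{eq:indep}
U(y,y')=\int\E_{0\le u<Q^{3G+3D}}\e\Bigl(\sum_\nu\beta_\nu\,\s^I(u+t_\nu)\Bigr)\dmu+O(R/Q).
\end{equation}

Let $M=Q^{6D+1}$ and $f_\nu(x)=\e\bigl(\beta_\nu\s_q(\lfloor M\{x\}\rfloor)\bigr)$. The integrand in~\eqref{eq:U} is $\prod_\nu f_\nu(x_\nu)$, and the one in~\eqref{eq:indep} is $\int_0^1\prod_\nu f_\nu(x_\nu+x)\,\mathrm dx$.

Let $\tilde f_\nu$ be the convolution of $f_\nu$ with the Fej\'er kernel $\Phi_{MQ^2}$. Then $\lvert\tilde f_\nu\rvert\le1$, and $f_\nu(x)-\tilde f_\nu(x)\ll1/Q$ unless $\lVert Mx\rVert\le1/Q$. The exceptional set has Lebesgue measure $2/Q$ in $[0,1)$. By Lemma~\ref{lem:equi}(i) and Lemma~\ref{lem:ET} with $H=Q$, we also have $\mu(\lVert Mx_\nu\rVert\le1/Q)\ll1/Q$. So in both integrals we may replace every $f_\nu$ by $\tilde f_\nu$, with error $O(R/Q)$.

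The product $\prod_\nu\tilde f_\nu(x_\nu)$ is a combination of at most $(2MQ^2)^R\le N^\eta$ exponentials $\e(\sum v_\nu x_\nu)$. The coefficients have modulus at most $1$, and $\lvert\sum v_\nu\rvert\le RMQ^2\le Q^{7D}$. Integration over $x$ retains exactly the terms with $\sum v_\nu=0$. By Lemma~\ref{lem:equi}(i), the other terms contribute $O(N^{-2\eta})$. This proves~\eqref{eq:indep}.

It remains to verify~\eqref{eq:good} for many intervals. Choose $w$ with $24R\le q^w<24qR$. Among the $\kappa$ digit indices of block $3G$, fix $V=\lfloor\kappa/(2w+2)\rfloor\gg\kappa/r$ disjoint intervals of length $2w+2$. For $\nu\ne0$, let $V_\nu$ be the number of these intervals for which $t_\nu$ violates the condition in~\eqref{eq:good}. It depends only on $\blk_{3G}(t_\nu)=\lfloor Q\{t_\nu/Q^{3G}\}\rfloor$.

For a uniformly distributed block, $V_\nu$ would be binomial with parameters $V$ and $2q^{-w}$. By Lemma~\ref{lem:equi}(ii) and Lemma~\ref{lem:ET} with $H=Q^2$, each value of the block has $\mu$-measure at most $2/Q$. Markov's inequality for $2^{V_\nu}$ therefore gives
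\[\mu\Bigl(V_\nu\ge\frac V{2R}\Bigr)\le2\cdot2^{-V/(2R)}\bigl(1+2q^{-w}\bigr)^V\le2\exp\Bigl(-\frac V{4R}\Bigr).\]
Outside these $R-1$ events, at least $V/2$ intervals satisfy~\eqref{eq:good}. Lemma~\ref{lem:corr} and~\eqref{eq:indep} yield
\[
U(y,y')\ll\frac RQ+R\exp\Bigl(-\frac V{4R}\Bigr)+\exp\Bigl(-\frac{\sigma^2V}{96q^3R}\Bigr)
\ll R\exp\Bigl(-\frac{c\,\sigma^2\kappa}{rR}\Bigr)
\]
for some $c=c(q,\ell)>0$.

The same bound holds for $\E_{y,y'}\lvert U(y,y')\rvert$, because the excluded pairs contribute $O(r/Q)$. Insert it into~\eqref{eq:CS}. We have $R^{2^{-r-1}}\ll1$, $\kappa\gg(\log N)/G$, and $2^rrRG\le\exp(O(r))$. Hence
\[S\ll N^{-\sigma^2\exp(-O(r))}.\]
Since $r\ll A\log A$, this proves Proposition~\ref{prp:main}.\qed

\section{Deducing the theorems}\label{sec:deduce}
By~\eqref{eq:Xisize}, for large $N$ we have
\begin{equation}\label{eq:small}
\lVert v\vartheta\rVert=\lvert v\vartheta\rvert\ge N^{-1/4}\qquad\bigl(\vartheta\in\Xi,\ v\in\Z,\ 0<\lvert v\rvert\le N^{1/25}\bigr).
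\end{equation}

\subsection{Proof of Theorem~\ref{thm:uniform}}
We may assume that $N$ is large. Then $\lvert\Lambda(P)\rvert\le d!N^{1/30}\le N^{1/25}$, so~\eqref{eq:small} implies~\eqref{eq:hyp}. Apply Proposition~\ref{prp:main} with $\delta=1/100$.\qed

\subsection{Proof of Theorem~\ref{thm:short}}
We may assume that $y$ is large in terms of $P$ and $\ell$. The polynomial $n\mapsto P(x+n)$ is then $(y,2dA)$-admissible, and its leading coefficient is that of $P$. Detect the congruences by characters, that is, average over $\alpha\in\{0,1/m,\dots,(m-1)/m\}^\ell$. The vector $\alpha=0$ gives the main term $y/m^\ell$. Every other $\alpha$ has $\sigma\ge1/m$, because $\gcd(m,q-1)=1$. Theorem~\ref{thm:uniform} bounds the error by $Cy^{1-c}$ with $c=m^{-2}(2dA)^{-2dCA}$. As $A\ge2$, we have $c\ge A^{-C'A}$ for some $C'$ independent of $A$.\qed

\subsection{Proof of Theorem~\ref{thm:level}}
Let $x$ be large. Apply Proposition~\ref{prp:main} with
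\[\ell=1,\qquad N=\lfloor x^{\varepsilon/2}\rfloor,\qquad A=4d/\varepsilon,\qquad\delta=1/(100dC_0).\]
Write $\Lambda=\Lambda(P)$, so that $1\le\Lambda\le N^{1/100}$. Call a positive integer $b$ \emph{exceptional} if $\lVert\Lambda b^d\vartheta\rVert<N^{-1/2}$ for some $\vartheta\in\Xi$. We claim that for every $M\ge1$, at most $MN^{-\delta}$ elements of $[M]$ are exceptional.

Put $B=N^{2\delta}$, so that $B^{C_0}=N^{1/(50d)}$. If $M\le B^{C_0}$, there are no exceptional $b\in[M]$, by~\eqref{eq:small}. Suppose that $M>B^{C_0}$ and that the claim fails. Then a single $\vartheta\in\Xi$ accounts for at least $M/B$ exceptional $b$. Lemma~\ref{lem:weyl}(ii) gives a positive integer $b'\le N^{1/100}$ with $\lVert b'\Lambda\vartheta\rVert\le N^{1/100-1/2}$. This contradicts~\eqref{eq:small}, and the claim follows.

The term with index $b$ in Theorem~\ref{thm:level} is trivially $O(x/b)$. By the claim and a dyadic decomposition, the exceptional $b$ contribute $O(xN^{-\delta}\log x)$.

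For any other $b$, cut the progression into segments $\{n_0+bn:n\in[N]\}$ and a remainder of fewer than $N$ terms. On each segment, the polynomial $n\mapsto P(n_0+bn)$ is $(N,A)$-admissible. Its leading coefficient is $\Lambda b^d/d!$, so it satisfies~\eqref{eq:hyp}. Detecting the congruence by characters as before, we bound the term with index $b$ by $O((x/b)N^{-c}+N)$, for some $c>0$. The whole sum is therefore
\[\ll x\bigl(N^{-\delta}+N^{-c}\bigr)\log x+x^{1-\varepsilon/2},\]
which proves the theorem.\qed

\section*{Final remarks}
\begin{enumerate}
\item Some condition on the leading coefficient is needed in Theorem~\ref{thm:uniform}. If $2^u>N^d$, then $\tm((2^u+1)n^d)=\mathtt0$ for all $n\le N$. Similarly, $\tm((bn)^3)=\mathtt0$ when $b=2^u+1$ and $3n^3<2^u$. So equidistribution fails for some individual moduli in the range of Theorem~\ref{thm:level} when $\varepsilon$ is small. The assumption $d\ge2$ is needed in Theorem~\ref{thm:short}, since the word $\mathtt{000}$ does not occur in $\tm$.
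\item We do not claim that the range~\eqref{eq:range} is optimal. Comparison with a random sequence suggests equidistribution in all intervals whose length is a suitable power of $\log x$. Our argument does not reach this, because each of its roughly $A\log A$ applications of Cauchy--Schwarz halves the exponent. For the same reason, the savings are far from square-root cancellation.
\end{enumerate}

\end{document}
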